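\documentclass[12pt, a4paper]{amsart}
\usepackage[hmargin=30mm, vmargin=25mm, includefoot, twoside]{geometry}
\usepackage{amssymb, mathrsfs, xspace, enumerate}
\usepackage{hyperref}

\newtheorem{prop}{Proposition}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\newtheorem*{thm*}{Theorem}
\newtheorem*{prop*}{Proposition}

\newcommand{\vareps}{\varepsilon}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\inv}{^{-1}}
\newcommand{\cat}{{\upshape CAT($0$)}\xspace}
\DeclareMathOperator{\Fix}{Fix}

\begin{document}

\title{Lipschitz centres in CAT(0) spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ be a complete CAT(0) space of finite dimension $n$, for instance a Hadamard manifold. We prove that every Lipschitz map from a subset of any metric space to $X$ extends to the whole space, with a loss depending only on $n$. The same holds for spaces with a conical bicombing. The proof yields an equivariant Lipschitz substitute for the circumcentre, from which we derive a fixed point theorem.
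\end{abstract}

\bigskip

A metric space $X$ is an \textbf{absolute Lipschitz retract} with constant $C$ if every $\lambda$-Lipschitz map $A \to X$, defined on a subset $A$ of an arbitrary metric space $Z$, has a $C\lambda$-Lipschitz extension $Z \to X$. Euclidean spaces have this property, whereas infinite-dimensional Hilbert spaces do not~\cite{Lin}. Lang, Pavlovi\'c and Schroeder~\cite{LPS} established it for Hadamard manifolds that are homogeneous, or of pinched negative curvature, or two-dimensional, and left the case of a general Hadamard manifold open. Lang and Schlichenmaier~\cite{LS} obtained it for complete \cat spaces of finite Nagata dimension, and J{\o}rgensen and Lang~\cite{JL} deduced the case of Hadamard $3$-manifolds. To our knowledge the problem has remained open from dimension four onwards.

A natural approach is to attach a convex function on $X$ to each point of $Z$ and to take its minimiser. This fails already for circumcentres in the plane, which are only H\"older continuous: a convex function may be very flat near its minimum. In their work on regular elements, Caprace and Zadnik~\cite{CZ} exploit a situation where such flatness is excluded. If a totally disconnected locally compact group acts continuously, properly and cocompactly on a geodesically complete \cat space, then \textbf{Alexandrov angle rigidity} \cite[Proposition~6.8]{CM} provides $\vareps_0>0$ such that every elliptic element $g$ satisfies
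\begin{equation}\label{eq:rigid}
d(x,gx) \geq \vareps_0\, d(x, \Fix g) \qquad \text{for all } x.
\end{equation}
They play this rigidity against an almost straight configuration. We use the same kind of inequality where no group is available to supply it. The point of this note is that in finite dimension \emph{every} coercive convex function can be modified, in a canonical and Lipschitz way, so as to grow linearly away from its minimum, at a uniform rate.

Only a weak form of non-positive curvature is needed. Following~\cite{DL}, a \textbf{conical bicombing} on $X$ is a choice of constant speed geodesics $\sigma_{xy}\colon [0,1] \to X$ from $x$ to $y$ such that
$$
d(\sigma_{xy}(t), \sigma_{x'y'}(t)) \leq (1-t)\,d(x,x') + t\,d(y,y').
$$
A set is \textbf{convex} if it contains $\sigma_{xy}$ whenever it contains $x$ and $y$. A function $f$ is \textbf{convex} if $f(\sigma_{xy}(t)) \leq (1-t)f(x)+tf(y)$ for all $x,y,t$. Distance functions to points and to convex sets are convex. We write $\dim X \leq n$ if every compact subset of $X$ has covering dimension at most $n$. For \cat spaces this is Kleiner's geometric dimension~\cite{Kle}.

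\emph{Throughout, $X$ is a non-empty complete metric space with a conical bicombing and $\dim X \leq n$, where $n \geq 1$.} It need not be locally compact.

\begin{thm*}
The space $X$ is an absolute Lipschitz retract with a constant $C$ depending only on $n$.

In particular, so is every Hadamard manifold, and every complete \cat space of finite dimension.
\end{thm*}

Our proof gives $C \leq \exp(O(n^3))$, which is surely far from optimal. It also provides an analogue of the Steiner point of a Euclidean convex body.

\begin{cor}\label{cor:Steiner}
One can choose a point in each non-empty bounded closed convex subset of $X$ so that the choice is $C$-Lipschitz for the Hausdorff distance and commutes with all isometries preserving the bicombing.
\end{cor}

For a finite set $S$ of isometries, let $L(S) = \inf_x \max_{s \in S} d(x,sx)$ and let $S^m$ be the set of products of $m$ elements of $S$. Breuillard and Fujiwara~\cite{BF} proved that $L(S^m) \geq \frac{\sqrt m}{2} L(S)$ in \cat spaces. In finite dimension the growth is linear.

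\begin{cor}\label{cor:growth}
If $S = S\inv$ is a finite set of isometries of $X$, then $L(S^m) \geq \frac m C L(S)$ for all $m \geq 1$.
\end{cor}

This allows one to run the closing argument of~\cite{CZ} without cocompactness. Recall that $X$ is a \textbf{uniformly convex Busemann space} if the $\sigma_{xy}$ are its only geodesics and for each $a>0$ there is $\delta(a) \in (0,1)$ such that $d(p, \sigma_{xy}(\frac12)) \leq (1-\delta(a))R$ whenever $d(p,x), d(p,y) \leq R$ and $d(x,y) \geq aR$.

\begin{cor}\label{cor:fix}
Assume that $X$ is a uniformly convex Busemann space. Let $G$ be a finitely generated group of isometries whose elements all have fixed points and satisfy~\eqref{eq:rigid} with a common $\vareps_0>0$.

Then $G$ fixes a point. In particular, this holds if $G$ has bounded exponent.
\end{cor}

For \cat spaces, the bounded exponent case is \cite[Theorem~1.2(2)]{HIJKW}, whose proof uses random walks and harmonic maps. Schillewaert~\cite{Sch} has a local-to-global fixed point theorem for \cat spaces with a uniform elliptic gap. What is new in Corollary~\ref{cor:fix} is thus the passage to Busemann spaces. The conjectures of Haettel and Osajda~\cite{HO} suggest that uniform convexity is superfluous; we do not prove this.

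\medskip
All these statements come from a single construction. Fix $o \in X$ and let $\mathscr F$ be the set of continuous convex functions $f$ on $X$ such that $f - d(\cdot,o)$ is bounded. We denote the supremum norm by $\|\cdot\|$.

\begin{prop}\label{main}
There is a map $c \colon \mathscr F \to X$ with the following properties, where $C$ depends only on $n$.
\begin{enumerate}[\upshape (i)]
\item $d(c(f), c(f')) \leq C \|f-f'\|$ for all $f,f' \in \mathscr F$.
\item $c(d(\cdot,K)) \in K$ for every non-empty bounded closed convex set $K$. In particular $c(d(\cdot,x)) = x$.
\item If $g$ is an isometry and both $f$ and $f \circ g\inv$ lie in $\mathscr F$, then $c(f \circ g\inv) = g\,c(f)$.
\end{enumerate}
\end{prop}

Corollary~\ref{cor:Steiner} is immediate, since $\|d(\cdot,K) - d(\cdot,K')\|$ is the Hausdorff distance between $K$ and $K'$.

\begin{proof}[Proof of the theorem]
Let $\varphi \colon A \to X$ be $\lambda$-Lipschitz, with $\varnothing \neq A \subset Z$. For $z \in Z$, set
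$$
f_z(x) = \sup_{a \in A} \big( d(x, \varphi(a)) - \lambda\, d(z,a) \big).
$$
If $z \in A$, the triangle inequality gives $f_z = d(\cdot, \varphi(z))$. Moreover $f_z \leq f_{z'} + \lambda\, d(z,z')$ for all $z,z' \in Z$. Hence each $f_z$ is finite, and at bounded distance from $d(\cdot,o)$. Being a supremum of convex $1$-Lipschitz functions, it lies in $\mathscr F$. By (i) and (ii), the map $z \mapsto c(f_z)$ is a $C\lambda$-Lipschitz extension of $\varphi$.
\end{proof}

For a finite set $T$ of isometries, write $|T|_x = \max_{t \in T} d(x,tx)$.

\begin{proof}[Proof of Corollary~\ref{cor:growth}]
We show more precisely that for all $x \in X$ and $m \geq 1$ there is $x' \in X$ with
\begin{equation}\label{eq:improve}
|S|_{x'} \leq \frac C m\, |S^m|_x \qquad \text{and} \qquad d(x,x') \leq Cm\,|S|_x.
\end{equation}
Let $\lambda = |S^m|_x/m$ and let $\ell$ be the word length on $\langle S \rangle$. Cutting a word into blocks of length $m$, we get $d(x,gx) \leq \lambda\, \ell(g) + m|S|_x$ for all $g \in \langle S \rangle$. Therefore the function
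$$
f = \sup_{g \in \langle S \rangle} \big( d(\cdot, gx) - \lambda\, \ell(g) \big)
$$
satisfies $\|f - d(\cdot,x)\| \leq m|S|_x$ and lies in $\mathscr F$. For $s \in S$, the function $f \circ s\inv$ is given by the same formula with $\ell(s\inv g)$ in place of $\ell(g)$. Thus it lies in $\mathscr F$ as well, and $\|f \circ s\inv - f\| \leq \lambda$. By Proposition~\ref{main}, the point $x' = c(f)$ satisfies~\eqref{eq:improve}.
\end{proof}

The next lemma adapts the proof of \cite[Proposition~5]{CZ}, which in turn builds on Swenson's argument \cite[Theorem~11]{Swe}. The pigeonhole principle replaces cocompactness. The selection of good times and the estimate~$(*)$ below follow Karlsson and Margulis~\cite{KM}.

\begin{lem}\label{lem:closing}
Let $X$ and $G$ be as in Corollary~\ref{cor:fix}. There is $\beta \in (0,1)$ such that for every non-empty finite set $T \subset G$ and every $x \in X$ we have
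$$
|T^N|_x \leq (1-\beta)\, N\, |T|_x, \qquad \text{where } N = 2\,\#T+4.
$$
\end{lem}

\begin{proof}
Set $\kappa = \delta(\vareps_0/2)$, $\alpha = \kappa/4$, $\eta = \delta(\alpha)/2$ and $\beta = \eta/128$. We start with an observation on three points $u,v,q$ with $r = d(u,v)>0$.
\begin{itemize}
\item[$(*)$] If $d(q,v) \leq d(q,u) - (1-\eta)r$, then the point $v' \in [u,q]$ at distance $(1-\eta)r$ from $u$ satisfies $d(v,v') \leq \alpha r$.
\end{itemize}
Indeed, the midpoint $w$ of $[v,v']$ satisfies $d(q,w) \leq d(q,v')$ by convexity, so that $d(u,w) \geq (1-\eta)r$. Since $\eta < \delta(\alpha)$, uniform convexity yields $(*)$.

Suppose that the lemma fails. Then $|T|_x>0$, and after rescaling $|T|_x=1$. There are $t_1, \dots, t_N \in T$ such that the points $x_i = t_1 \cdots t_i x$ satisfy $d(x_0,x_N) > (1-\beta)N$. For $1 \leq l \leq N$, put
$$
e_l = 2 - \big(d(x_0,x_l) - d(x_0,x_{l-1})\big) - \big(d(x_N,x_{l-1}) - d(x_N,x_l)\big).
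$$
Each bracket is at most $1$, so $e_l \geq 0$, and $\sum_l e_l < 2\beta N$. Call an interval $[a,b] \subset [0,N]$ with integer endpoints \emph{heavy} if $\sum_{a<l\leq b} e_l > \frac \eta 8 (b-a)$. Call $i \in \{1, \dots, N-1\}$ \emph{good} if it lies in no heavy interval. In a minimal family of heavy intervals with the same union as all of them, no point is covered three times. The total length of such a family is thus at most $32\beta N/\eta = N/4$, and it covers at most $N/2$ integers. Hence there are more than $\#T$ good indices.

Let $i$ be good and $j \neq i$. Put $q = x_N$ if $j>i$ and $q = x_0$ if $j<i$. Then
$$
d(q,x_j) \leq d(q,x_i) - (1-\tfrac \eta 8)|j-i| \leq d(q,x_i) - (1-\eta)\, d(x_i,x_j),
$$
and in particular $d(x_i,x_j) \geq 1/2$. Let $z_{i,j}$ be the point of $[x_i,x_j]$ at distance $1/4$ from $x_i$. By $(*)$ and the conical inequality, $z_{i,j}$ is within $\alpha/4$ of the point of $[x_i,q]$ at distance $(1-\eta)/4$ from $x_i$. Consequently
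\begin{equation}\label{eq:chords}
d(z_{i,j}, z_{i,i+1}) \leq \alpha/2 \ \text{ if } j>i, \qquad d(z_{i,j}, z_{i,i-1}) \leq \alpha/2 \ \text{ if } j<i.
\end{equation}
We also have $d(x_{i-1},x_{i+1}) \geq d(x_0,x_{i+1}) - d(x_0,x_{i-1}) \geq 2-\eta/4$, whence $d(z_{i,i-1}, z_{i,i+1}) \geq 1/2 - \eta/4$. Applying $(*)$ to $u = z_{i,i-1}$, $v = x_i$ and $q = z_{i,i+1}$, we see that $x_i$ is within $\alpha/4$ of the segment $[z_{i,i-1}, z_{i,i+1}]$.

Now choose good indices $i<j$ with $t_i = t_j$, and let $g = (t_1\cdots t_j)(t_1 \cdots t_i)\inv$. Then $gx_i = x_j$ and $gx_{i-1} = x_{j-1}$, so $gz_{i,i-1} = z_{j,j-1}$. By~\eqref{eq:rigid}, there is a point $p$ fixed by $g$ such that $R = d(p,x_i) = d(p,x_j)$ satisfies $\vareps_0 R/2 \leq d(x_i,x_j) \leq 2R$. The midpoint of $[x_i,x_j]$ is then within $(1-\kappa)R$ of $p$. By convexity, $z_{i,j}$ and $z_{j,i}$ are within $R - \kappa/4$ of $p$. By~\eqref{eq:chords}, the points $z_{i,i+1}$ and $z_{i,i-1} = g\inv z_{j,j-1}$ are within $R - \kappa/4 + \alpha/2$ of $p$, and so is the segment joining them. Hence $R \leq R - \kappa/4 + 3\alpha/4 < R$, which is absurd.
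\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:fix}]
Let $S = S\inv$ be a non-empty finite generating set. Define $m_0=1$ and $m_{k+1} = m_k(2\,\#S^{m_k}+4)$. Lemma~\ref{lem:closing} gives $|S^{m_k}|_x \leq (1-\beta)^k m_k |S|_x$ for all $x$. Fix $k$ with $C(1-\beta)^k \leq 1/2$. By~\eqref{eq:improve}, for every $x$ there is $x'$ with $|S|_{x'} \leq |S|_x/2$ and $d(x,x') \leq Cm_k|S|_x$. Iterating, we obtain a Cauchy sequence whose limit is fixed by $G$.

Finally, suppose that $g^e=1$ and let $x \in X$. The function $f = \max_i d(\cdot,g^ix)$ is $g$-invariant and $\|f - d(\cdot,x)\| \leq e\, d(x,gx)$. So $c(f)$ is a fixed point of $g$ at distance at most $Ce\, d(x,gx)$ from $x$. Thus a group of bounded exponent satisfies the hypothesis.
\end{proof}

\medskip

We turn to Proposition~\ref{main}, whose proof has three steps. We first define an operator $\mathscr T$ on convex functions, which adds to $F$ a penalised distance to the farthest point. We then show that if $\mathscr TF$ is almost minimal on a $k$-dimensional box, then $F$ is almost minimal, in a weaker sense, on a $(k+1)$-dimensional box. After $n$ applications of $\mathscr T$, a segment of almost minimal points would therefore produce a box of dimension $n+1$, which cannot exist. The absence of such segments is the desired analogue of~\eqref{eq:rigid}.

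Taking successive centres goes back to Brodski\u{\i} and Milman~\cite{BM}. The triangular way in which the box is built recalls James's criterion for reflexivity~\cite{Jam}, and our notion of almost minimality is the one in Ekeland's principle~\cite{Eke}. The dimension enters only through the following classical fact.

\begin{prop*}[\textbf{Partitions of a cube}]
If $\Phi \colon [0,1]^{n+1} \to X$ is continuous, then the images of some two opposite faces intersect.
\end{prop*}

\begin{proof}
Otherwise we get $n+1$ pairs of disjoint closed sets in the image of $\Phi$, which is a compact metric space of dimension at most $n$. By the theorem on partitions \cite[Theorem~1.7.9]{Eng}, they can be separated by closed sets with empty intersection. The preimages of these sets separate the opposite faces of the cube and have empty intersection, contradicting \cite[Theorem~1.8.1]{Eng}.
\end{proof}

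Let $\mathscr C$ be the set of continuous convex functions $F$ such that $F - d(\cdot,o)$ is bounded below. For $F \in \mathscr C$, set
$$
F^*(x) = \sup_{y \in X} \big( d(x,y) - 2F(y) \big) \qquad \text{and} \qquad \mathscr TF = F + F^*.
$$
The function $F^*$ is finite, convex, $1$-Lipschitz and bounded below by $-2F(o)$. Hence $\mathscr TF \in \mathscr C$. Notice also that $\|\mathscr TF - \mathscr TF'\| \leq 3\|F-F'\|$.

A \textbf{$k$-box} of \textbf{size} $s>0$ and \textbf{thickness} $\theta \in (0,1]$ is a map $\Phi \colon [0,1]^k \to X$ such that $d(\Phi(u),\Phi(v)) \leq s\|u-v\|_1$ for all $u,v$, and such that the images of any two opposite faces are at distance at least $\theta s$. Such a box is \textbf{$\vareps$-low} for a function $H$ if every point $z$ of its image satisfies
$$
H(z) \leq H(y) + \vareps\,(s + d(y,z)) \qquad \text{for all } y \in X.
$$

\begin{prop}\label{prop:box}
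For all $k \geq 1$ and $\theta \in (0,1]$ there is $\vareps = \vareps(k,\theta) \in (0,1)$, independent of $X$, such that the following holds for every $F \in \mathscr C$.

If some $k$-box of size $s$ and thickness $\theta$ is $\vareps$-low for $\mathscr TF$, then some $(k+1)$-box of size $s$ and thickness $\theta/48$ is $2$-low for $F$.
\end{prop}

\begin{proof}
Dividing both the metric and $F$ by $s$, we may assume that $s=1$. Set
$$
\eta = \frac{\theta}{80}, \qquad q = \lceil k/\eta \rceil, \qquad N = (q+1)^k, \qquad \vareps = \frac{\eta}{(k+2)N}.
$$
Let $\Phi$ be the given box and $Q$ its image, which is compact of diameter at most $k$. Write $H = \mathscr TF$ and $M = \max_Q H$. Since $\Phi$ is $\vareps$-low for $H$ and $F^*$ is $1$-Lipschitz, we have
\begin{equation}\label{eq:oneside}
F(z) \leq F(y) + 2\,d(y,z) + \vareps \qquad \text{for all } z \in Q,\ y \in X.
\end{equation}

For every $p \in X$, the function
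$$
h_p = F + d(\cdot,p) - 2F(p)
$$
is convex, and $H = \sup_p h_p$. We claim that a single one of these functions is close to $M$ on the whole of $Q$. Let $z_1, \dots, z_N$ be the images under $\Phi$ of the points with coordinates in $\frac 1 q \ZZ$. Every point of $Q$ is within $\eta$ of one of them. Define $b_1 = z_1$ and $b_i = \sigma_{b_{i-1}z_i}(1/i)$, and let $b = b_N$. By induction, every convex function $h$ satisfies
$$
h(b) \leq \frac 1 N \sum_{i=1}^N h(z_i).
$$
In particular $d(b,z) \leq k$ for all $z \in Q$. As $\Phi$ is $\vareps$-low, it follows that $H(b) \geq M - (k+1)\vareps$. Choose $p$ such that $h = h_p$ satisfies $h(b) \geq M - (k+2)\vareps$. The numbers $M - h(z_i)$ are non-negative because $h \leq H$, and their mean is at most $(k+2)\vareps$. Therefore $h(z_i) \geq M - \eta$ for every $i$. By~\eqref{eq:oneside} we have $h(y) \geq h(z_i) - 3\,d(y,z_i) - \vareps$ for all $y$ and $i$. Choosing $i$ with $d(y,z_i) \leq d(y,Q) + \eta$, we obtain
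\begin{equation}\label{eq:lower}
h(y) \geq M - 5\eta - 3\,d(y,Q) \qquad \text{for all } y \in X.
\end{equation}

Next we show that $h(p)$ is considerably smaller than $M$. Put $D = M - h(p) = M + F(p)$. Let $z \in Q$ and pick $z' \in Q$ with $d(z,z') \geq \theta/2$. The inequalities $h_{z'}(z) \leq M$ and $h_z(z') \leq M$ read
$$
F(z) + d(z,z') - 2F(z') \leq M \qquad \text{and} \qquad F(z') + d(z,z') - 2F(z) \leq M.
$$
Adding twice the second to the first gives $M + F(z) \geq d(z,z') \geq \theta/2$. Moreover $h(z) \leq M$ means that $2D \geq M + F(z) + d(z,p)$. Hence, for all $z \in Q$,
\begin{equation}\label{eq:D}
D \geq \theta/4, \qquad d(z,p) \leq 2D \qquad \text{and} \qquad F(p) - F(z) \leq D.
\end{equation}

The new box is obtained by pushing $Q$ towards $p$. Let $t = \theta/(8D)$, so that $0 < t \leq 1/2$, and define $\Phi' \colon [0,1]^k \times [0,1] \to X$ by
$$
\Phi'(u,\tau) = \sigma_{\Phi(u)\,p}(\tau t).
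$$
By~\eqref{eq:D}, each path $\tau \mapsto \Phi'(u,\tau)$ has speed at most $\theta/4$. Together with the conical inequality, this shows that $\Phi'$ has size $1$. It also shows that the images of the first $k$ pairs of opposite faces remain at distance at least $\theta/2$. The image of the face $\tau=0$ is $Q$. If $y$ lies in the image of the face $\tau=1$, then by convexity
$$
h(y) \leq (1-t)M + t\,h(p) = M - \theta/8.
$$
So~\eqref{eq:lower} gives $3\,d(y,Q) \geq \theta/8 - 5\eta = \theta/16$. Thus $\Phi'$ has thickness $\theta/48$.

Finally, let $w = \Phi'(u,\tau)$ and $z = \Phi(u)$. By convexity and~\eqref{eq:D}, we have $F(w) \leq F(z) + tD = F(z) + \theta/8$. Using~\eqref{eq:oneside} and $d(z,w) \leq \theta/4$, we get
$$
F(w) \leq F(y) + 2\,d(y,w) + \tfrac 58 \theta + \vareps \leq F(y) + 2\,(1 + d(y,w))
$$
for all $y \in X$. So $\Phi'$ is $2$-low for $F$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{main}]
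Set $\theta_k = 48^{1-k}$, $\vareps_k = \vareps(k,\theta_k)$ and $\Lambda_k = 2/\vareps_{k+1} > 2$. Given $f \in \mathscr F$, define functions in $\mathscr C$ by
$$
f_{n+1} = f \qquad \text{and} \qquad f_k = \mathscr T(\Lambda_k f_{k+1}) \quad \text{for } k = n, \dots, 1.
$$
We claim that
\begin{equation}\label{eq:sharp}
\vareps_1\, d(x,y) \leq \max\{f_1(x), f_1(y)\} - \inf f_1 \qquad \text{for all } x,y \in X.
\end{equation}
If this fails for some $x,y$, then $s = d(x,y)$ is positive, and $f_1 \leq \inf f_1 + \vareps_1 s$ along $\sigma_{xy}$. So $\sigma_{xy}$ is a $1$-box of size $s$ and thickness $\theta_1=1$ which is $\vareps_1$-low for $f_1$. Suppose that $k \leq n$ and that some $k$-box of size $s$ and thickness $\theta_k$ is $\vareps_k$-low for $f_k$. Proposition~\ref{prop:box} provides a $(k+1)$-box of size $s$ and thickness $\theta_{k+1}$ which is $2$-low for $\Lambda_k f_{k+1}$, that is, $\vareps_{k+1}$-low for $f_{k+1}$. By induction we reach an $(n+1)$-box. Its opposite faces have disjoint images, which is impossible. The claim follows.

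By~\eqref{eq:sharp}, minimising sequences for $f_1$ are Cauchy. Hence $f_1$ attains its minimum at a unique point, which we call $c(f)$, and
$$
f_1(x) - \min f_1 \geq \vareps_1\, d(x, c(f)) \qquad \text{for all } x \in X.
$$
For $f,f' \in \mathscr F$ we deduce that
$$
\vareps_1\, d(c(f), c(f')) \leq f_1(c(f')) - f_1(c(f)) \leq 2\,\|f_1 - f_1'\| \leq 2 \cdot 3^n \Lambda_1 \cdots \Lambda_n \|f-f'\|.
$$
This proves (i) with $C = 2 \cdot 3^n \Lambda_1 \cdots \Lambda_n/\vareps_1$. Since $\log(1/\vareps_k) = O(k^2)$, we have $\log C = O(n^3)$. Property (iii) holds because the definition of $f_1$ involves only $f$ and the metric.

To prove (ii), recall that $\mathscr T$ adds a $1$-Lipschitz function to its argument. Thus $f_1 = af + r$, where $a = \Lambda_1 \cdots \Lambda_n$ and $r$ is $b$-Lipschitz with
$$
\frac b a = \sum_{k=1}^n \frac 1 {\Lambda_k \cdots \Lambda_n} < 1.
$$
Let $f = d(\cdot,K)$ and $x \notin K$. Pick $y \in K$ with $b\, d(x,y) < a\, d(x,K)$. Then $f_1(y) = r(y) \leq r(x) + b\,d(x,y) < f_1(x)$, so $x \neq c(f)$. Hence $c(f) \in K$.
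\end{proof}

\begin{thebibliography}{HIJKW}

\bibitem[BF]{BF} E.~Breuillard and K.~Fujiwara, \emph{On the joint spectral radius for isometries of non-positively curved spaces and uniform growth}, Ann. Inst. Fourier \textbf{71} (2021), 317--391.

\bibitem[BM]{BM} M.~S. Brodski\u{\i} and D.~P. Milman, \emph{On the center of a convex set}, Dokl. Akad. Nauk SSSR \textbf{59} (1948), 837--840.

\bibitem[CM]{CM} P.-E. Caprace and N.~Monod, \emph{Isometry groups of non-positively curved spaces: structure theory}, J. Topol. \textbf{2} (2009), 661--700.

\bibitem[CZ]{CZ} P.-E. Caprace and G.~Zadnik, \emph{Regular elements in CAT(0) groups}, Groups Geom. Dyn. \textbf{7} (2013), 535--541.

\bibitem[DL]{DL} D.~Descombes and U.~Lang, \emph{Convex geodesic bicombings and hyperbolicity}, Geom. Dedicata \textbf{177} (2015), 367--384.

\bibitem[Eke]{Eke} I.~Ekeland, \emph{On the variational principle}, J. Math. Anal. Appl. \textbf{47} (1974), 324--353.

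\bibitem[Eng]{Eng} R.~Engelking, \emph{Dimension theory}, North-Holland, Amsterdam, 1978.

\bibitem[HO]{HO} T.~Haettel and D.~Osajda, \emph{Locally elliptic actions, torsion groups, and nonpositively curved spaces}, arXiv:2110.12431.

\bibitem[HIJKW]{HIJKW} J.~Hou, H.~Izeki, R.~Ji, A.~Karlsson and Y.~Wu, \emph{Torsion subgroups and fixed-point rigidity in CAT(0) geometry}, arXiv:2603.26158.

\bibitem[Jam]{Jam} R.~C. James, \emph{Weak compactness and reflexivity}, Israel J. Math. \textbf{2} (1964), 101--119.

\bibitem[JL]{JL} M.~J{\o}rgensen and U.~Lang, \emph{Geodesic spaces of low Nagata dimension}, Ann. Fenn. Math. \textbf{47} (2022), 83--88.

\bibitem[KM]{KM} A.~Karlsson and G.~A. Margulis, \emph{A multiplicative ergodic theorem and nonpositively curved spaces}, Comm. Math. Phys. \textbf{208} (1999), 107--123.

\bibitem[Kle]{Kle} B.~Kleiner, \emph{The local structure of length spaces with curvature bounded above}, Math. Z. \textbf{231} (1999), 409--456.

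\bibitem[LPS]{LPS} U.~Lang, B.~Pavlovi\'c and V.~Schroeder, \emph{Extensions of Lipschitz maps into Hadamard spaces}, Geom. Funct. Anal. \textbf{10} (2000), 1527--1553.

\bibitem[LS]{LS} U.~Lang and T.~Schlichenmaier, \emph{Nagata dimension, quasisymmetric embeddings, and Lipschitz extensions}, Int. Math. Res. Not. (2005), no.~58, 3625--3655.

\bibitem[Lin]{Lin} J.~Lindenstrauss, \emph{On nonlinear projections in Banach spaces}, Michigan Math. J. \textbf{11} (1964), 263--287.

\bibitem[Sch]{Sch} J.~Schillewaert, \emph{A local-to-global fixed point theorem for CAT(0) spaces with a uniform elliptic gap}, arXiv:2610.41468.

\bibitem[Swe]{Swe} E.~L. Swenson, \emph{A cut point theorem for CAT(0) groups}, J. Differential Geom. \textbf{53} (1999), 327--358.

\end{thebibliography}
\end{document}
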